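# Measure treeability does not imply treeability, and treeability is $\mathbf\Sigma^1_2$-complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a countable Borel equivalence relation that is treeable almost everywhere for every Borel probability measure, but is not treeable. We show that treeability of countable Borel equivalence relations is $\mathbf\Sigma^1_2$-complete, even among measure treeable relations, and that a treeable $\Delta^1_1$ relation need not have a $\Delta^1_1$ treeing. The proof uses infinite gadgets, in the spirit of Grebík and Vidnyánszky, as presentations of free groups.

## 1. Introduction

A *graphing* of a countable Borel equivalence relation (CBER) $E$ is a Borel graph whose components are the $E$-classes. A *treeing* is an acyclic graphing, and $E$ is *treeable* if it has one. It is *measure treeable* if, for every Borel probability measure, it is treeable on a conull Borel set. See [JKL, K3] for background.

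We consider three questions. Does measure treeability imply treeability? How complex is treeability? Is treeability effective? To our knowledge all three were open. Their counterparts for hyperfiniteness are well-known problems [DJK, FSV].

**Previous results.** Obstructions to treeability were found by Adams [Ad], Adams–Spatzier [AS], Gaboriau [Ga], and recently Tserunyan–Tucker-Drob [TT]. Each shows that treeability fails for some measure, so none separates the two notions. Baire category alone gives no obstruction, since every CBER is hyperfinite on a comeager set [KM, Theorem 12.1]. For Ramsey-theoretic methods applied to relations generated by commuting functions, whose classes may be uncountable, see [BILV].

On the positive side, Conley, Gaboriau, Marks and Tucker-Drob [CGMT] proved measure treeability for free actions of surface groups and of many other groups. Chen, Tserunyan and Tucker-Drob [CTT] proved that finite index extensions of treeable relations are treeable.

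As for complexity, Adams and Kechris [AK] proved that Borel reducibility between two varying CBERs is $\mathbf\Sigma^1_2$-complete; see also [CM]. Building on [TV], Frisch, Shinko and Vidnyánszky [FSV] proved that hyperfiniteness is $\mathbf\Sigma^1_2$-complete *if* the increasing union problem has a negative answer.

**New results.** We answer all three questions in ZFC.

**Theorem A.** *There is a measure treeable CBER that is not treeable.*

**Theorem B.** *The set of Borel codes of treeable CBERs is $\mathbf\Sigma^1_2$-complete. In fact, for every $\mathbf\Sigma^1_2$ set $M\subseteq\mathbb N^{\mathbb N}$ there is a Borel family $(E^a)_{a\in\mathbb N^{\mathbb N}}$ of measure treeable CBERs such that $E^a$ is treeable if and only if $a\in M$.*

*Consequently, the non-treeable CBERs have no countable basis under Borel reducibility, and indeed no basis given by a $\mathbf\Sigma^1_2$ set of codes.*

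**Theorem C.** *There is a treeable $\Delta^1_1$ CBER with no $\Delta^1_1$ treeing.*

All three come from one construction. A *tree on $\mathbb N$* is a possibly empty set $T\subseteq\mathbb N^{<\mathbb N}$ closed under initial segments, and $[T]$ is its set of infinite branches.

**Main Theorem.** *To every Borel family $(T_t)_{t\in P}$ of trees on $\mathbb N$, with $P$ standard Borel, Section 3 associates a CBER $E$ such that:*

1. *$E$ is measure treeable;*
2. *$E$ is treeable if and only if there is a Borel map $t\mapsto p_t$ with $p_t\in[T_t]$ for all $t\in P$.*

**The method.** Grebík and Vidnyánszky [GV] place linear equations along variants of the graph $\mathbb G_0$ of [KST]. Acyclicity lets them solve finitely many levels of such a gadget by elimination. Baire category forces an asymptotic condition on every Borel solution of the whole gadget.

We use non-commutative equations of the same kind as relators. Elimination then produces free bases, and hence treeings. Conversely, given a treeing, we apply Baire category to the base space of the gadgets and Gaboriau's theory of cost to probability spaces lying over it. This extracts a bound for a branch of $T_t$.

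## 2. Preliminaries

All graphs are locally countable, and $E_G$ is the connectedness relation of $G$. We freely use the Lusin–Novikov theorem, and the fact that category and measure quantifiers preserve Borelness [K2, 18.10, 16.1, 17.25]. By the Feldman–Moore theorem, every locally countable Borel graph has a Borel proper edge coloring with colors in $\mathbb N$.

Suppose a CBER $A$ preserves a finite measure $\mu$. The *cost* of a Borel graph $G\subseteq A$ is $\frac12\int\deg_G\,d\mu$, and $\operatorname{cost}(A)$ is the infimum of the costs of the graphings of $A$. We do not normalize $\mu$. Cost is additive over finite partitions into invariant Borel sets.

We use two substantial theorems.

* **Gaboriau** [Ga, Théorème 1]. Every treeing of such a relation $A$ has cost equal to $\operatorname{cost}(A)$.
* **Gao–Jackson** [GJ]. The orbit relation of a Borel action of a countable abelian group is hyperfinite. In particular, it is treeable.

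The first lemma is a Kurosh-type statement (compare [Al]). Its proof adapts the Voronoi construction of [JKL, Proposition 3.3].

**Lemma 1.** *Let $S'\subseteq S$ be acyclic Borel graphs on $X$. Let $A\subseteq E_S$ be a CBER on a Borel set $Z\subseteq X$, preserving a finite measure on $Z$. Then*
$$\operatorname{cost}(A\cap E_{S'})\le\operatorname{cost}(A).$$

*Proof.* Fix a Borel proper edge coloring of $S$. Let $K$ be an $A$-class, and let $y$ lie in the $S$-component containing $K$. Order the walks from $y$ to $K$ first by the number of steps outside $S'$, then by length, and then lexicographically by their color sequences. This is a well-order. Let $q_K(y)\in K$ be the endpoint of the least walk.

We have $q_K(y)=y$ for $y\in K$. A final segment of a least walk is least, so the fibers of $q_K$ are connected. Contracting them gives a tree with vertex set $K$. The map $(a,y)\mapsto q_{[a]_A}(y)$ is Borel, so these trees form a Borel treeing $S_A$ of $A$.

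Suppose $a,b\in K$ are joined by an $S'$-path. Each vertex $y$ of this path has a walk to $K$ inside $S'$, so $q_K(y)\mathrel{E_{S'}}y$. The image of the path under $q_K$ therefore connects $a$ to $b$ in $S_A\cap E_{S'}$. Thus $S_A$ contains a graphing of $A\cap E_{S'}$. Since $\operatorname{cost}(S_A)=\operatorname{cost}(A)$, the lemma follows. ∎

**Lemma 2.** *Let $F$ be a free group with basis $B\sqcup J_0\sqcup J_1\sqcup\cdots$, and put $F_j=\langle B\cup\bigcup_{i<j}J_i\rangle$. For $a\in J_j$, let $r_a=\alpha_a a^{\pm1}\beta_a$ with $\alpha_a,\beta_a\in F_j$. Then the endomorphism $\theta$ fixing $B$ and sending each $a$ to $r_a$ is an automorphism. In particular, the quotient of $F$ by the normal closure of the $r_a$ is free on $B$.*

*Proof.* We show by induction that $\theta$ restricts to an automorphism of each $F_j$. It is the identity on $F_0$. On $F_{j+1}=F_j*\langle J_j\rangle$, it is a composition of two automorphisms. The first acts as $\theta$ on $F_j$ and fixes $J_j$. The second fixes $F_j$ and sends each $a\in J_j$ to $r_a$. ∎

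Here is a special case, obtained by grading vertices by their distance from a root.

> **Forest basis.** Suppose $F$ is free on generators $v_x$ indexed by the vertices of a forest. Choose one root in each component and orient the edges arbitrarily. Then the generators at the roots, together with the elements $v_x^{-1}v_y$ for oriented edges $(x,y)$, form a basis of $F$.

## 3. The construction

### 3.1. The gadgets

Let $W$ be the set of $x\in\mathbb Z^{\mathbb N}$ whose support $\{i:x(i)\ne0\}$ is infinite. It is a dense $G_\delta$ set, hence Polish. For $s\in\mathbb Z^{<\mathbb N}$, let $W_s$ be the set of elements of $W$ extending $s$.

The group $\Delta=\bigoplus_{\mathbb N}\mathbb Z$ acts freely on $W$ by addition. Write $[x]$ for the orbit of $x$, and put
$$\ell_j(x)=\min\{i\ge j:x(i)\ne0\}.$$
This is nondecreasing in $j$ and depends only on the support of $x$.

Call a tuple $(s_0,\dots,s_{k-1})$ of finite integer sequences *admissible* if $k\ge1$ and $|s_0|\le k$. Fix a recursive list of admissible tuples
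$$\sigma_L=(s_{L,0},\dots,s_{L,k_L-1})\qquad(L\in\mathbb N)$$
in which each occurs infinitely often and $|s_{L,n}|\le L$ always holds. To get one, start with any list having infinitely many repetitions of each tuple, and replace entries violating the length bound by $(\varnothing)$.

For $L\in\mathbb N$, $n<k_L$ and $c\in W$, define
$$x^\pm(L,n,c)=s_{L,n}{}^\frown 0^{\,L-|s_{L,n}|}{}^\frown(\pm(n+1))^\frown c.$$
For fixed $(L,c)$, these $2k_L$ points lie in one orbit and have pairwise different $L$-th coordinates. We say that $(L,c)$ *lies in* that orbit. Note that
$$\ell_{|s_{L,n}|}\big(x^\pm(L,n,c)\big)=L.\tag{1}$$

Let $G_n$ be the graph on $W$ with edges
$$e(L,n,c)=\{x^-(L,n,c),x^+(L,n,c)\}\qquad(k_L>n,\ c\in W).$$
Call $L$ the *level* of this edge. Its endpoints differ only in the sign of coordinate $L$. So an edge determines $L$ and $c$, and the support is constant on each component of $G_n$.

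Each $G_n$ is acyclic. Otherwise, let $L$ be the largest level in a cycle. All vertices of the cycle agree beyond coordinate $L$, so the cycle has exactly one edge of level $L$. Coordinate $L$ then changes exactly once around the cycle, which is impossible.

### 3.2. The groups

Fix a Borel family $(T_t)_{t\in P}$. Call $L$ *$t$-active* if there is **no** $\tau\in T_t$ of length $k_L$ satisfying
$$\tau(n)\le|s_{L,n}|\quad\text{for all }n<k_L.$$

For an orbit $C$, let $F_C$ be the free group on a symbol $z$ and symbols $v(n,x)$, where $n\in\mathbb N$ and $x\in C$. For $(L,c)$ lying in $C$, put
$$u(L,n,c)=v\big(n,x^-(L,n,c)\big)^{-1}\,v\big(n,x^+(L,n,c)\big),$$
$$r(L,c)=u(L,0,c)\,u(L,1,c)\cdots u(L,k_L-1,c).$$
Let $\Gamma_{t,C}$ be the quotient of $F_C$ by the relations $r(L,c)=1$, for all $(L,c)$ lying in $C$ with $L$ $t$-active.

**Lemma 3.** *For every $n\in\mathbb N$ and $x\in C$, the group $\Gamma_{t,C}$ is free and has a basis containing $z$ and $v(n,x)$ as distinct elements.*

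*Proof.* Choose roots in all the forests $G_j|C$, making $x$ a root of $G_n|C$. Then $z$, the root generators and all the elements $u(L,j,c)$ form a basis of $F_C$. In this basis, $u(L,0,c)$ occurs once in $r(L,c)$ and in no other relator. Apply Lemma 2, with $J_0$ the set of elements $u(L,0,c)$ for $t$-active $L$. ∎

The bases in Lemma 3 are not claimed to depend on $C$ in a Borel way.

### 3.3. The equivalence relation

Let $Y_{t,C}$ be the set of injections $\omega:\Gamma_{t,C}\to2^{\mathbb N}$. It is conull for the product $\mu_{t,C}$ of the fair coin measures. The action $(\gamma\omega)(\beta)=\omega(\beta\gamma)$ of $\Gamma_{t,C}$ on $Y_{t,C}$ is free and preserves $\mu_{t,C}$. Define
$$X=\{(t,x,\omega):t\in P,\ x\in W,\ \omega\in Y_{t,[x]}\},$$
$$(t,x,\omega)\mathrel E(t',x',\omega')\iff t=t',\quad [x]=[x'],\quad\omega'\in\Gamma_{t,[x]}\,\omega.$$

We now specify the Borel structure. Let $F$ be the free group on $z$ and symbols $v(n,\delta)$, for $n\in\mathbb N$ and $\delta\in\Delta$. Let $\iota_x:F\to F_{[x]}$ be the isomorphism fixing $z$ and sending $v(n,\delta)$ to $v(n,x+\delta)$. Let $\pi_{t,x}:F\to\Gamma_{t,[x]}$ be its composition with the quotient map.

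For fixed $w\in F$, the condition that $\iota_x(w)$ is one of the imposed relators is Borel in $(t,x)$. Since $F$ is countable, so is the condition $\pi_{t,x}(w)=1$. Replacing $\omega$ by $\xi=\omega\circ\pi_{t,x}$ identifies $X$ with the Borel set
$$\{(t,x,\xi)\in P\times W\times(2^{\mathbb N})^F:\ \forall w,w'\ (\xi(w)=\xi(w')\iff\pi_{t,x}(w)=\pi_{t,x}(w'))\}.$$

For $\delta\in\Delta$ and $w\in F$, the map
$$(t,x,\omega)\mapsto(t,x+\delta,\pi_{t,x}(w)\omega)\tag{2}$$
acts on $\xi$ by a fixed permutation of coordinates, so it is Borel. The union of the graphs of these countably many maps is $E$. Hence $E$ is a CBER.

In these coordinates, $\mu_{t,[x]}$ is the image of the product measure on $(2^{\mathbb N})^F$ under
$$\eta\mapsto\xi,\qquad\xi(w)=\eta(w^*).\tag{3}$$
Here $w^*$ is the first word, in a fixed recursive enumeration of $F$, with $\pi_{t,x}(w^*)=\pi_{t,x}(w)$. This map is jointly Borel in $(t,x,\eta)$. So, for every Borel set $Q\subseteq X$, the function
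$$(t,x)\mapsto\mu_{t,[x]}\{\omega:(t,x,\omega)\in Q\}$$
is Borel.

## 4. Building treeings by elimination

For $D\subseteq P\times W$, put $X_D=\{(t,x,\omega)\in X:(t,x)\in D\}$.

**Proposition 4.** *Let $D\subseteq P\times W$ be Borel and $\Delta$-invariant. For $n\in\mathbb N$, let $h_n:D\to\mathbb N$ be a Borel function such that $h_n(t,x)$ depends only on $t$ and the support of $x$. Suppose that whenever $L$ is $t$-active and $(t,x^+(L,0,c))\in D$,*
$$L<h_n\big(t,x^+(L,n,c)\big)\quad\text{for some }n<k_L.\tag{4}$$
*Then $E|X_D$ is treeable.*

*Proof.* Fix $t$ and an orbit $C$ with $\{t\}\times C\subseteq D$. We first define a basis of $\Gamma_{t,C}$ without arbitrary choices.

**Step 1: a basis of $F_C$.** The function $h_n(t,\cdot)$ is constant on each component of $G_n|C$. Call an edge of $G_n|C$ *low* if its level is less than this constant.

The subgraph of low edges has finite components, since moving from $x$ along low edges can only change signs below coordinate $h_n(t,x)$. Root each of these finite components at its lexicographically least vertex. We obtain a forest basis of $F_C$ consisting of:

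* the element $z$;
* the generators $v(n,x)$, where $x$ is a root for the low subgraph of $G_n|C$;
* the elements $u(L,n,c)$, where $e(L,n,c)$ is low.

**Step 2: elimination.** Let $L$ be $t$-active, with $(L,c)$ lying in $C$. By (4), some $e(L,n,c)$ is low. For the least such $n$, call $u(L,n,c)$ the *pivot* of $r(L,c)$. Different relators have different pivots. Let $J_L$ be the set of pivots of level $L$, and let $B_{t,C}$ be the set of basis elements that are not pivots.

Consider a factor $u(L,n,c)$ of $r(L,c)$ other than the pivot. If its edge is low, the factor belongs to $B_{t,C}$.

If its edge is not low, then $h_n(t,x^\pm(L,n,c))\le L$. Each of the two generators $v(n,x^\pm(L,n,c))$ is a word in a root generator and the elements attached to the edges of its low component. All these edges have level less than $L$.

In both cases the factor belongs to $\langle B_{t,C}\cup\bigcup_{j<L}J_j\rangle$. By Lemma 2, $B_{t,C}$ is a free basis of $\Gamma_{t,C}$. It contains $z$.

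**Step 3: the treeing.** Give each $b\in B_{t,C}\setminus\{z\}$ a *location* $x_b\in C$. The location of $v(n,x)$ is $x$, and that of $u(L,n,c)$ is $x^+(L,n,c)$. Let $S_1$ consist of the edges
$$\{(t,x_b,\omega),(t,x_b,b\omega)\},$$
for all $t,C,b$ as above and $\omega\in Y_{t,C}$. For fixed $w\in F$, the condition that $\iota_x(w)$ belongs to $B_{t,[x]}\setminus\{z\}$ and is located at $x$ is Borel in $(t,x)$. Thus $S_1$ is Borel.

The abelian group $\Delta\times\mathbb Z$ acts on $X_D$ in a Borel way by
$$(\delta,i)\cdot(t,x,\omega)=(t,x+\delta,z^i\omega).$$
By the Gao–Jackson theorem, its orbit relation has a treeing $S_0$. We claim that $S_0\cup S_1$ is a treeing of $E|X_D$.

Fix an $E$-class. Identify it with $C\times\Gamma_{t,C}$ through $(x,\gamma)\mapsto(t,x,\gamma\omega_0)$, for a suitable $\omega_0$. The $S_0$-components are trees with vertex sets $C\times\langle z\rangle\gamma$. Contract them. The resulting multigraph has the cosets $\langle z\rangle\gamma$ as vertices. For each pair $(b,\gamma)$ with $b\in B_{t,C}\setminus\{z\}$, it has one edge joining $\langle z\rangle\gamma$ to $\langle z\rangle b\gamma$.

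This is exactly the Cayley tree of $(\Gamma_{t,C},B_{t,C})$ with its $z$-lines contracted, so it is a tree. Therefore $S_0\cup S_1$ is a tree on the class. ∎

**Corollary 5.** *If there is a Borel map $t\mapsto p_t\in[T_t]$, then $E$ is treeable.*

*Proof.* Take $D=P\times W$ and $h_n(t,x)=\ell_{p_t(n)}(x)+1$. Suppose $L$ is $t$-active. Since $p_t|k_L\in T_t$, there is $n<k_L$ with $|s_{L,n}|<p_t(n)$. By (1) and the monotonicity of $\ell_j$ in $j$, this $n$ satisfies (4). ∎

**Corollary 6.** *$E$ is measure treeable.*

*Proof.* For $g\in\mathbb N^{\mathbb N}$, let
$$W(g)=\{x\in W:\ell_k(x)<g(k)\text{ for all but finitely many }k\}.$$
This set is Borel and $\Delta$-invariant. On $D=P\times W(g)$, define
$$h_n(t,x)=\max\Big(\{g(n+1)\}\cup\{\ell_k(x)+1:k\in\mathbb N,\ \ell_k(x)\ge g(k)\}\Big).$$
The maximum is over a finite set that depends only on $n$ and the support of $x$.

To check (4), let $(L,c)$ lie in an orbit contained in $W(g)$, and put $k=k_L$. If $L<g(k)$, then $n=k-1$ works. Otherwise, let $x=x^+(L,0,c)$. Admissibility gives $|s_{L,0}|\le k$, so by (1),
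$$g(k)\le L\le\ell_k(x).$$
Hence $h_0(t,x)>\ell_k(x)\ge L$, and $n=0$ works. So $E|X_D$ is treeable.

Now let $\nu$ be any Borel probability measure on $X$. Choose $g$ such that, for every $k$,
$$\nu\{(t,x,\omega):\ell_k(x)\ge g(k)\}<2^{-k}.$$
By the Borel–Cantelli lemma, the invariant Borel set $X_{P\times W(g)}$ is $\nu$-conull. ∎

## 5. Extracting a branch from a treeing

**Proposition 7.** *If $E$ is treeable, there is a Borel map $t\mapsto p_t\in[T_t]$.*

*Proof.* Let $S$ be a treeing of $E$. Let $S_m$ consist of the edges of $S$ whose endpoints $(t,x,\omega)$ and $(t,x',\omega')$ satisfy $x(i)=x'(i)$ for all $i\ge m$. Put $E_m=E_{S_m}$. These relations increase to $E$. Define
$$\begin{aligned}f_{n,m}(t,x)={}&\mu_{t,[x]}\{\omega:(t,x,\omega)\mathrel{E_m}(t,x,z\omega)\}\\&+\mu_{t,[x]}\{\omega:(t,x,\omega)\mathrel{E_m}(t,x,v(n,x)\omega)\}.\end{aligned}$$
These functions are Borel, and they increase pointwise to $2$ as $m\to\infty$.

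By the Baire category theorem, for each $t$ and $n$ there is a pair $(m,s)$ such that
$$f_{n,m}(t,x)>2-2^{-n-2}\quad\text{for comeagerly many }x\in W_s.\tag{5}$$
Let $(m_n(t),s_n(t))$ be the first such pair in a fixed recursive enumeration. It is a Borel function of $t$.

**Claim.** *For every $t$ and every $k\ge\max(1,|s_0(t)|)$, there is $\tau\in T_t$ of length $k$ with $\tau(n)\le|s_n(t)|$ for all $n<k$.*

Suppose this fails for $t$ and $k$. The tuple $(s_0(t),\dots,s_{k-1}(t))$ is admissible, so it equals $\sigma_L$ for some $L\ge\max_{n<k}m_n(t)$. This $L$ is $t$-active.

Each map $c\mapsto x^\pm(L,n,c)$ is a homeomorphism of $W$ onto an open subset of $W_{s_n(t)}$. By (5), there is therefore a single $c\in W$ such that
$$f_{n,L}\big(t,x^\pm(L,n,c)\big)>2-2^{-n-2}\tag{6}$$
for all $n<k$ and both signs.

Let $C$ be the orbit in which $(L,c)$ lies. Write $\Gamma,Y,\mu$ for $\Gamma_{t,C},Y_{t,C},\mu_{t,C}$. For each of the $2k$ indices $i=(n,\pm)$, put
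$$x_i=x^\pm(L,n,c),\qquad v_i=v(n,x_i),\qquad Z_i=\{t\}\times\{x_i\}\times Y.$$
Give each $Z_i$ a copy of $\mu$, so that $Z=\bigsqcup_iZ_i$ has measure $2k$. Let $H\le\Gamma$ be generated by $z$ and the $v_i$. Define a measure preserving CBER $A\subseteq E$ on $Z$ by
$$(t,x_i,\omega)\mathrel A(t,x_j,\omega')\iff\omega'\in H\omega.$$

*An upper bound for $\operatorname{cost}(A)$.* The relator $r(L,c)$ is a word in the $v_i$ in which each occurs exactly once, and it is trivial in $\Gamma$. One of the $v_i$ is therefore redundant, so $H$ is generated by $2k$ elements. Use these generators on one fiber $Z_{i_0}$. Join each point of that fiber to the corresponding points of the other $2k-1$ fibers. This graphing shows that
$$\operatorname{cost}(A)\le2k+(2k-1)=4k-1.\tag{7}$$

*A lower bound for $\operatorname{cost}(A\cap E_L)$.* The points $x_i$ have different $L$-th coordinates, and edges of $S_L$ preserve that coordinate. Hence each $Z_i$ is invariant under $A\cap E_L$. Let $A_i$ be the restriction of $A\cap E_L$ to $Z_i$, regarded as a relation on $Y$.

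Fix $i=(n,\pm)$. By Lemma 3, $\Gamma$ has a free basis containing $z$ and $v_i$. The action on $Y$ is free, so the Schreier graph $R$ of this basis is a treeing of the $\Gamma$-orbit relation. In particular, $A_i\subseteq E_R$.

Let $R'\subseteq R$ consist of those edges $\{\omega,z\omega\}$ and $\{\omega,v_i\omega\}$ whose endpoints are $A_i$-related. Since $z,v_i\in H$, the cost of $R'$ is exactly $f_{n,L}(t,x_i)$. Also $E_{R'}\subseteq A_i$. Lemma 1, applied to $R'\subseteq R$, and Gaboriau's theorem give
$$\operatorname{cost}(A_i)\ge\operatorname{cost}(E_{R'})=\operatorname{cost}(R')=f_{n,L}(t,x_i).$$
Summing over $i$ and using (6), we get
$$\operatorname{cost}(A\cap E_L)>4k-2\sum_{n<k}2^{-n-2}>4k-1.\tag{8}$$

But Lemma 1, applied to $S_L\subseteq S$, gives $\operatorname{cost}(A\cap E_L)\le\operatorname{cost}(A)$. This contradicts (7) and (8), and proves the claim.

By the claim, the finitely branching tree
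$$T'_t=\{\tau\in T_t:\tau(n)\le|s_n(t)|\text{ for all }n<|\tau|\}$$
is infinite. By König's lemma it has a branch. Let $p_t$ be the leftmost one. A node of $T'_t$ lies on a branch exactly when it has extensions in $T'_t$ of every greater length. Thus $p_t$ is uniformly arithmetical in $T_t$ and $(s_n(t))_n$, so it is a Borel function of $t$. ∎

Corollaries 5 and 6 and Proposition 7 prove the Main Theorem.

## 6. Proofs of Theorems A, B and C

**Proof of Theorem A.** Apply the Main Theorem with $P$ a single point and the empty tree. ∎

For Theorem B we use the hardness of Borel uniformization, following the strategy of Adams and Kechris [AK]. We include a proof of the form we need.

**Lemma 8.** *For every $\mathbf\Sigma^1_2$ set $M\subseteq\mathbb N^{\mathbb N}$, there is a continuous family of trees $(T_{a,t})_{a,t\in\mathbb N^{\mathbb N}}$ such that $a\in M$ if and only if there is a Borel map $t\mapsto p_t\in[T_{a,t}]$.*

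*Proof.* Fix disjoint coanalytic sets $I_0,I_1\subseteq\mathbb N^{\mathbb N}$ that no Borel set separates [K2, §35.A]. Choose continuous families of nonempty trees $U_0(t)$, $U_1(t)$ and $V(a,b)$ such that:

* $t\in I_j$ if and only if $U_j(t)$ is well-founded;
* $a\in M$ if and only if $V(a,b)$ is well-founded for some $b\in\mathbb N^{\mathbb N}$.

Write $U_0,U_1,U_2$ for $U_0(t),U_1(t),V(a,b)$.

Say that $\varphi:\mathbb N^{<\mathbb N}\to\mathbb N^{<\mathbb N}$ *maps $U$ into $U'$* if $\varphi(U)\subseteq U'$ and $\varphi$ preserves proper extension on $U$. In that case, if $U'$ is well-founded then so is $U$.

Consider quadruples $(i,b,\varphi_0,\varphi_1)$, with $i\in\{0,1,2\}$, such that $\varphi_j$ maps $U_i$ into $U_j$ for $j=0,1$. This condition is closed jointly in $(a,t)$ and the quadruple. The space of all quadruples is homeomorphic to $\mathbb N^{\mathbb N}$. So the set of solutions can be identified with $[T_{a,t}]$, for a continuous family of trees.

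Suppose $a\notin M$. For $t\in I_j$ and any $b$, the only well-founded tree among $U_0,U_1,U_2$ is $U_j$. Every solution therefore has $i=j$. A Borel choice of solutions would separate $I_0$ from $I_1$, so there is none.

Suppose $a\in M$. Fix $b$ such that $U_2$ is well-founded, and let $\alpha<\omega_1$ be the rank of its root. Give rank $\infty$ to nodes lying on an infinite branch. For each countable ordinal $\beta$, the statement that a given node of $U_j$ has rank at least $\beta$ is Borel in $t$.

Let $i$ be the least index for which the root of $U_i$ has minimal rank. This rank is at most $\alpha$, so $i$ is Borel in $t$. Put $\varphi_j(\varnothing)=\varnothing$. For $\tau^\frown n\in U_i$, let $\varphi_j(\tau^\frown n)$ be the first immediate successor of $\varphi_j(\tau)$ in $U_j$ whose rank is at least that of $\tau^\frown n$. It exists because, inductively, $\varphi_j(\tau)$ has rank at least that of $\tau$. Set $\varphi_j=\varnothing$ off $U_i$.

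All these comparisons are with ranks at most $\alpha$. The resulting solution is therefore Borel in $t$. ∎

**Proof of Theorem B.** A CBER is treeable if and only if it is Borel reducible to the orbit relation on the free part of the shift $\mathbb F_2\curvearrowright2^{\mathbb F_2}$, where $\mathbb F_2$ is the free group of rank two [JKL, §3]. Being a CBER is $\mathbf\Pi^1_1$ in the codes, and Borel reducibility is $\mathbf\Sigma^1_2$ (see [FSV, §1]). This gives the upper bound.

Given $M$, apply Section 3 to the family from Lemma 8, with $(a,t)$ as the parameter. The section $E^a$ of the resulting Borel relation is exactly the relation built from $(T_{a,t})_t$. It is measure treeable, and it is treeable if and only if $a\in M$. Extending each $E^a$ by equality puts all of them on the Polish space $\mathbb N^{\mathbb N}\times W\times(2^{\mathbb N})^F$ and affects neither property. Codes for the sections of a Borel set can be chosen in a Borel way, which proves hardness.

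Finally, suppose a $\mathbf\Sigma^1_2$ set codes a basis, that is, a family of non-treeable CBERs such that every non-treeable CBER has a member Borel reducible to it. Then $a\notin M$ if and only if some member of the basis reduces to $E^a$. The complement of every $\mathbf\Sigma^1_2$ set would thus be $\mathbf\Sigma^1_2$, which is false. ∎

**Proof of Theorem C.** By a theorem of Kleene, there is a recursive tree $T$ on $\mathbb N$ that has a branch but no $\Delta^1_1$ branch (see [Mo, 4D]). Apply the construction with $P$ a single point and this tree. The definitions in Section 3 make $X$ and $E$ arithmetical over the recursively presented space $\mathbb Z^{\mathbb N}\times(2^{\mathbb N})^F$. By Corollary 5, $E$ is treeable.

Suppose $S$ is a $\Delta^1_1$ treeing, and follow the proof of Proposition 7. The maps (2) enumerate each class, so quantifying over paths is quantifying over integers. The relations $E_m$ are therefore uniformly $\Delta^1_1$.

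For a $\Delta^1_1$ set, comparison of the measures of its sections with rationals is $\Delta^1_1$, and so is comeagerness of its sections in basic open sets [K1]. Using (3) and the comeagerness of $W$ in $\mathbb Z^{\mathbb N}$, we see that (5) is a $\Delta^1_1$ condition on $(n,m,s)$.

Hence the sequence $(s_n)_n$ is $\Delta^1_1$. The branch of $T$ produced by Proposition 7 is arithmetical in this sequence, so it is $\Delta^1_1$ too. This is a contradiction. ∎

**Remark.** Our relations contain free measure preserving actions of non-abelian free groups, so they are not measure hyperfinite. They do not settle the corresponding questions for hyperfiniteness.
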